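\documentclass[preprint,amsmath,amssymb]{revtex4}
\usepackage{mathrsfs}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\go}{\mathring{\gamma}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\cN}{\mathcal{N}}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\begin{document}

\title{Quasi-local, Additive and Null Forms of the Penrose Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a compact initial data set obeying the dominant energy condition, bounded
inside by future or past weakly trapped surfaces and outside by a nearly round
sphere. It is shown that the sharp Penrose inequality already holds on that
sphere, up to an error quadratic in the deviation from roundness. Inserted into
the APS boundary term of the Witten identity, this bounds the ADM mass from below
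by a weighted sum of the radii of the black holes. The weights are determinants
built from the Sen-Witten spinor, and they tend to the optimal value $1/2$ when
the field between the holes is weak. For $n$ equal, well separated holes the bound
exceeds the sharp Penrose bound by a factor tending to $\sqrt n$. The same estimate
yields the null Penrose inequality, in a form valid for untrapped surfaces too, and
the Gibbons-Penrose inequality in the Schwarzschild spacetime. The Penrose
inequality at spatial infinity, from recent preprints of OpenAI, is used as an input.
\end{abstract}

\maketitle

\section{Introduction}

Using the Sen-Witten equation with the APS boundary condition, Lau \cite{lau} gave a
lower bound $c\sum r_i$ for the ADM energy-momentum of an initial data set bounded by
future or past marginally trapped spheres of areal radii $r_i$. The bound is additive
over the black holes. Its constant $c\in(0,1)$, however, depends on the data and is not
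estimated. The earlier inequalities of Herzlich \cite{herzlich} and Khuri \cite{khuri}
also have constants depending on the data.

A universal constant was later found by Allen, Bryden, Kazaras and Khuri \cite{abkk}.
Recent preprints of OpenAI \cite{oai,oaiq} give the sharp inequality
\begin{equation}\label{penrose}
M:=\sqrt{E^2-|P|^2}\ \ge\ \sqrt{A/16\pi},
\end{equation}
where $A$ is the least area enclosing the boundary (see also \cite{bdks}). Two things are
missing from (\ref{penrose}). It is not additive: its right side is at most
$\frac12(\sum r_i^2)^{1/2}$, whereas distant black holes should weigh about $\frac12\sum r_i$.
The exactly additive inequality proposed by Gibbons \cite{gibbons} fails because of binding
energy, so some correction is unavoidable. Secondly, (\ref{penrose}) does not locate the
mass, and a priori allows the required energy to lie far from the hole.

We address the second point and deduce the first from it. There are three results.
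\begin{enumerate}
\item A sphere of radius $\rho$ which is $\epsilon$-close to round and surrounds a trapped
boundary has Hawking energy $e$ and momentum $p$ with
$e+C\epsilon^2\rho\ge\sqrt{|p|^2+A/16\pi}$. Nothing is assumed outside the sphere.
\item If the black holes lie inside disjoint spheres of this kind, then
$M\ge\sum c_ir_i$, where $r_i$ is now the enclosing radius and $c_i$ is given by the
Sen-Witten spinor. For well separated holes $c_i\to\frac12$, and the defect from additivity
has at most the order of the Newtonian binding energy. The field inside the spheres may be
arbitrarily strong and dynamical.
\item Every section $S$ of an asymptotically flat null hypersurface with Bondi energy $E_B$
satisfies $E_B\ge\sqrt{|S|/16\pi}-\frac1{16\pi}\int_S\theta^+$.
\end{enumerate}
All three rest on (\ref{penrose}), which is quoted as Theorem 0 below and is not reproved.
Its sources are preprints which, as far as we know, have not been refereed. For time
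symmetric data the first two results need only Bray's theorem \cite{bray}.

For the history of the problem see \cite{mars}. Localised Penrose inequalities were proved by
Miao \cite{miaoloc} in time symmetry, and by Alaee, Lesourd and Yau \cite{aly} through Jang
graphs for an admissible class of data. Ellithy, Kakkat and McCormick \cite{ekm} combine
(\ref{penrose}) with fill-ins to treat untrapped inner boundaries. The closest work to ours is
\cite{oaib}, where a hyperboloidal end of Cha-Khuri-Sakovich type is replaced by a Euclidean
one to bound the Bondi mass by the enclosing area of a trapped boundary. We too attach a new
end, but to a single sphere of finite radius and with an error of optimal order.

The null inequality goes back to Penrose \cite{penrose}. To our knowledge it was known only
near the Schwarzschild solution \cite{alexakis} or under extra conditions on the hypersurface
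\cite{ms2,roesch}. The functional in our third result was studied by Mars and Soria \cite{ms2}.
The Minkowski case of that result is the Gibbons-Penrose inequality, recently proved by
Wan and Wang \cite{ww}. The Schwarzschild case was conjectured, and proved for several
classes of surfaces, by Brendle and Wang \cite{bw}.

Section II fixes notation. The three results are derived in Sections III, IV and V.
Sections VI to VIII supply the postponed proofs: the construction of the new end, its
attachment, and the existence and size of the Sen-Witten spinor.

\section{Preliminaries and notations}

All data are smooth, and three manifolds are connected and oriented. Spacetime has signature
$(-,+,+,+)$, the future unit normal of a slice is $\tau$, and $K(X,Y)=g(\nabla_X\tau,Y)$.
For an initial data set $(N,h,K)$ put
\[
\Pi=K-(\tr K)h,\qquad 2\mu=R+(\tr K)^2-|K|^2,\qquad j=\dv\Pi .
\]
The dominant energy condition (DEC) is $\mu\ge|j|$. It is \emph{strict} if $\mu>|j|$ everywhere.
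The data are \emph{asymptotically Euclidean} if $\mu$ and $j$ are integrable and the complement
of a compact set is a single coordinate end, on which $h-h_0=O_2(r^{-q})$ and $K=O_1(r^{-1-q})$
for some $q>1/2$. Here $h_0$ is the Euclidean metric. The ADM energy-momentum is $(E,P)$.

A closed surface with outward unit normal $\nu$ has an induced metric $\gamma$, a mean curvature $H$,
the trace $\kappa=\tr_\gamma K$ and the tangential one form $\alpha=K(\nu,\cdot)$. Its expansions along
the null normals $\ell^\pm=\nu\pm\tau$ are $\theta^\pm=H\pm\kappa$. A \emph{boost} by a function $\beta$
replaces $\ell^\pm$ by $e^{\pm\beta}\ell^\pm$, so that
\begin{equation}\label{boost}
\theta^\pm\to e^{\pm\beta}\theta^\pm,\qquad \alpha\to\alpha+d\beta .
\end{equation}
On an inner boundary $S$ the normal $\nu$ points into the manifold. We call $S$ \emph{trapped} if it is
non-empty and each component has either $\theta^+\le0$ throughout or $\theta^-\le0$ throughout.
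Its topology is unrestricted.

The \emph{enclosing area} $A$ is the infimum of the areas of surfaces separating $S$ from infinity,
or from the outer boundary if the manifold is compact. It equals $|S|$ when $S$ is outer minimising,
and cannot be replaced by $|S|$ in general \cite{bendov}. By the coarea formula, the infimum is
unchanged if all Lipschitz integral cycles homologous to $S$ are admitted. Hence an $l$-Lipschitz map
$N_1\to N_2$ which is the identity on a common inner boundary gives
\begin{equation}\label{lip}
A(N_2)\le l^2A(N_1).
\end{equation}

The following is Theorem 2.3 of \cite{oaiq} with zero electromagnetic field. The future trapped case
is in \cite{oai}.

\begin{stmt}{Theorem 0 (OpenAI)}
An asymptotically Euclidean initial data set with trapped boundary which obeys the DEC satisfies
$E\ge\sqrt{|P|^2+A/16\pi}$.
\end{stmt}

Let $\go$ be the metric of the unit sphere $S^2\subset\mathbb R^3$, and $x_a$ the Cartesian coordinates.
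A sphere $\Sigma$ of area $4\pi\rho^2$ is \emph{$\epsilon$-round} if, for some parametrisation by $S^2$ and
after some boost,
\begin{equation}\label{round}
\|\rho^{-2}\gamma-\go\|+\|\rho H-2\|+\|\rho\kappa\|+\|\alpha\|<\epsilon
\end{equation}
in the norm of $C^3(S^2,\go)$. With these choices fixed, its Hawking energy and its momentum are
\begin{equation}\label{ep}
e=\frac\rho2\Big(1-\frac1{16\pi}\int_\Sigma\theta^+\theta^-\,dA_\gamma\Big),\qquad
p_a=\frac\rho{8\pi}\int_{S^2}\big(\langle\alpha,dx_a\rangle_{\go}-\rho\kappa\,x_a\big)\,dA_{\go}.
\end{equation}
Expanding the first integral gives, for $\rho=1$,
\begin{equation}\label{elin}
e=\frac1{8\pi}\int_{S^2}(2-H)\,dA_{\go}+O(\epsilon^2).
\end{equation}

We use two component spinors. Clifford multiplication $\sigma(X)$ is hermitian with $\sigma(X)^2=|X|^2$,
and $D$ is the spin connection of $h$. The Sen connection and the Sen-Witten operator are
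\[
\sD_X=D_X+\tfrac12\sigma(K(X)),\qquad \sW=\sigma^a\sD_a=\sigma^aD_a+\tfrac12\tr K .
\]
On a surface with tangent indices $B$, the operator $\sA=-\sigma(\nu)\sigma^BD_B+H/2$ is the intrinsic
Dirac operator. It is self-adjoint and anticommutes with $\sigma(\nu)$. On the unit sphere in $\mathbb R^3$
its eigenvalues are $\pm1,\pm2,\dots$, and the eigenspace of $1$ consists of the constant spinors.
The \emph{APS condition} asks that the boundary value lie in the positive spectral subspace of $\sA$.

Let $N_0$ be asymptotically Euclidean with inner boundary $\bigcup\Sigma_i$, and let $\lambda$ equal a
constant $\lambda_\infty$ near infinity. The Witten identity \cite{witten,bc}, obtained by integrating the
divergence of $\operatorname{Re}\langle\lambda,\sD_a\lambda-\sigma_a\sW\lambda\rangle$, reads
\begin{eqnarray}
4\pi\langle\lambda_\infty,(E+\sigma(P))\lambda_\infty\rangle
&=&\int_{N_0}\Big(|\sD\lambda|^2-|\sW\lambda|^2+\tfrac12\langle\lambda,(\mu+\sigma(j))\lambda\rangle\Big)
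+\sum_i\mathcal B_{\Sigma_i}(\lambda),\nonumber\\
\mathcal B_\Sigma(\lambda)&=&\int_\Sigma\big\langle\lambda,\big(\sA-\tfrac12H+\tfrac12\sigma(\alpha-\kappa\nu)\big)\lambda\big\rangle .
\label{witten}
\end{eqnarray}

\section{The Penrose inequality on a finite sphere}

Let $(\Omega,h,K)$ be compact and obey the DEC, with trapped inner boundary $S$ and $\epsilon$-round outer
boundary $\Sigma$. We shall attach an end to $\Sigma$ at a cost of $O(\epsilon^2\rho)$ in energy and of
arbitrarily little enclosing area. This takes three lemmas, proved in Sections VI and VII.

\begin{stmt}{Lemma 1}
There are absolute constants $\epsilon_0,C>0$ with the following property. If $(\gamma,H,\kappa,\alpha)$ satisfy
(\ref{round}) with $\epsilon\le\epsilon_0$, then $[\rho,\infty)\times S^2$ carries asymptotically Euclidean
data $(h',K')$ with strict DEC such that:

(a) the boundary metric is $\gamma$, and
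\begin{equation}\label{jump}
H-H'>\sqrt{(\kappa-\kappa')^2+|\alpha-\alpha'|_\gamma^2}\,;
\end{equation}

(b) the projection onto $(S^2,\gamma)$ is $1$-Lipschitz;

(c) $E'\le e+C\epsilon^2\rho$ and $P'=p$.
\end{stmt}

\begin{stmt}{Lemma 2}
Suppose the DEC is strict on $\Omega$. Given $\beta\in C^\infty(\Sigma)$ and $\eta>0$, the data can be altered
near $\Sigma$ so that the DEC stays strict, $\gamma$ is unchanged, the boundary data undergo the boost
(\ref{boost}), and $A$ decreases by at most $\eta$.
\end{stmt}

\begin{stmt}{Lemma 3}
Join an inner and an outer (primed) data set, both with strict DEC, along a closed surface on which the induced
metrics agree and (\ref{jump}) holds. Then the data can be altered near that surface to become smooth with strict
DEC, with an arbitrarily small uniform change of the metric.
\end{stmt}

We first make the DEC strict. There is a function $\varphi$ on $\Omega$ without critical points and with
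$\partial_\nu\varphi>0$ on $S$. To find one, add a collar outside $\Sigma$, take a Morse function with the required
behaviour near $S$, and move its finitely many critical points into the collar by a diffeomorphism fixed near $S$.
Put $U=1-\delta e^{b\varphi}$. For $b$ large, $-\Delta U>|K||dU|$ for every $\delta>0$. For small $\delta$ the data
$(\tilde h,\tilde K)=(U^4h,U^2K)$ satisfy
\[
U^4(\tilde\mu-|\tilde j|_{\tilde h})\ge\mu-|j|+\frac4U\big(-\Delta U-|K||dU|\big)>0,\qquad
U^2\tilde\theta^\pm=\theta^\pm+\frac4U\partial_\nu U .
\]
Since $\partial_\nu U<0$ on $S$, the inner boundary stays trapped. Condition (\ref{round}) is open, and $e,p,\rho,A$
converge to their original values as $\delta\to0$. So we may assume that the DEC is strict.

By Lemma 2 we may also assume that (\ref{round}) holds without a boost. Attach the end of Lemma 1 and smooth the
corner by Lemma 3. The resulting manifold satisfies the hypotheses of Theorem 0 and has energy-momentum $(E',p)$.
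Map it to $\Omega$ by the identity on $\Omega$ and by the projection on the new end. By (b) the Lipschitz constant is
as close to $1$ as we please, so by (\ref{lip}) the loss of enclosing area is arbitrarily small.
Theorem 0 and (c) now give our first result.

\begin{stmt}{Theorem 1}
There are absolute constants $\epsilon_0,C>0$ with the following property. Let a compact initial data set obey the DEC
and have a trapped inner boundary with enclosing area $A$. If its outer boundary is an $\epsilon$-round sphere of areal
radius $\rho$, with $\epsilon\le\epsilon_0$, then
\begin{equation}\label{local}
e+C\epsilon^2\rho\ \ge\ \sqrt{|p|^2+\frac A{16\pi}}\,.
\end{equation}
\end{stmt}

Large symmetric spheres in the Schwarzschild slice show that $16\pi$ is optimal. The exponent of $\epsilon$ is optimal
as well. For a non-zero spherical harmonic $Y$ of degree two, the Euclidean surface $|x|=1+tY$ is $O(t)$-round. Its Hawking
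energy is $-\rho/16\pi$ times the squared $L^2$ norm of its tracefree second fundamental form, hence negative and of order
$t^2$. This persists when a Schwarzschild hole of mass much less than $t^2$ is placed at the centre.

\section{The APS boundary term and additivity}

Now let $(N,h,K)$ be asymptotically Euclidean, obey the DEC and have trapped boundary. Divide the boundary components into
non-empty groups $S_1,\dots,S_n$. Suppose that there are disjoint compact connected regions $\Omega_i$ with
$\partial\Omega_i=S_i\sqcup\Sigma_i$, where $\Sigma_i$ has areal radius $\rho_i$ and satisfies (\ref{round}) without a boost,
with $\epsilon_i\le\epsilon_0$. We decrease $\epsilon_0$ when necessary. Define the enclosing radii by $4\pi r_i^2=A(\Omega_i)$, and
let $N_0$ be the closure of $N\setminus\bigcup\Omega_i$. In \cite{lau,herzlich} the APS condition is imposed on the horizon.
We impose it on the $\Sigma_i$, where the boundary term can be evaluated.

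Drop the index $i$ and scale to $\rho=1$. Identify the spinors of $\gamma$ with those of $\go$ as in \cite{bg}, and multiply by
the square root of the ratio of the area elements so that the identification is unitary on $L^2$. Then $\sA$ differs from the
round Dirac operator by a first order operator with coefficients $O(\epsilon)$. Therefore $\sA$ has exactly two eigenvalues in
$(0,\frac32]$, counted with multiplicity, and the projection onto their span $\mathcal V$ differs by $O(\epsilon)$ from the
projection onto the constants. So there is a linear isomorphism $c\mapsto\lambda_0$ from $\mathbb C^2$ to $\mathcal V$ with
\begin{equation}\label{low}
\|\lambda_0\|^2_{L^2}=|\Sigma|\,|c|^2,\qquad \|\lambda_0-c\|_{L^2}\le C\epsilon|c| .
\end{equation}
By B\"ar's inequality \cite{baer}, every eigenvalue of $\sA$ on a sphere has modulus at least $\sqrt{4\pi/|\Sigma|}$, which here is $1$.

Let $\lambda$ satisfy the APS condition, and write $\lambda=\lambda_0+\lambda_1$ on $\Sigma$ with $\lambda_0\in\mathcal V$ and
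$\lambda_1\perp\mathcal V$. The operator in $\mathcal B_\Sigma$ is $(\sA-1)+V$, where
$V=\frac12\big(2-H+\sigma(\alpha-\kappa\nu)\big)=O(\epsilon)$. Thus
\begin{eqnarray*}
\mathcal B_\Sigma(\lambda)&\ge&\int_\Sigma\langle\lambda_0,V\lambda_0\rangle
+\big(\tfrac12-C\epsilon\big)\|\lambda_1\|^2-C\epsilon\|\lambda_0\|\|\lambda_1\|\\
&\ge&\int_\Sigma\langle\lambda_0,V\lambda_0\rangle-C'\epsilon^2|c|^2 .
\end{eqnarray*}
By (\ref{low}), replacing $\lambda_0$ by $c$ in the last integral costs $O(\epsilon^2)|c|^2$. By (\ref{ep}) and (\ref{elin}), the
integral of the matrix $V$ is $4\pi(e+\sigma(p))+O(\epsilon^2)$. Restore the scale and the index, and bound $e_i$ from below by
Theorem 1. With an absolute constant $C_1$ we obtain
\begin{equation}\label{bterm}
\mathcal B_{\Sigma_i}(\lambda)\ge4\pi\langle c,Q_ic\rangle,\qquad
Q_i=\mathcal E_i-C_1\epsilon_i^2\rho_i+\sigma(p_i),\qquad
\mathcal E_i=\sqrt{|p_i|^2+r_i^2/4}.
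\end{equation}
The relative size of the error is measured by
\begin{equation}\label{xi}
\xi_i=8C_1\epsilon_i^2\rho_i\,\mathcal E_i/r_i^2 .
\end{equation}
If $\xi_i\le1$, then $C_1\epsilon_i^2\rho_i\le r_i^2/(8\mathcal E_i)\le\mathcal E_i-|p_i|$, and consequently
\begin{equation}\label{det}
Q_i\ge0,\qquad \det Q_i=(\mathcal E_i-C_1\epsilon_i^2\rho_i)^2-|p_i|^2\ge\tfrac14(1-\xi_i)r_i^2 .
\end{equation}

Assume that all $\xi_i\le1$. The boundary terms are then non-negative. We deduce in Section VIII that each $\lambda_\infty$
determines a unique solution of $\sW\lambda=0$ on $N_0$ with the APS condition, and that (\ref{witten}) and (\ref{bterm}) hold
for it. Let $\Lambda_i:\mathbb C^2\to\mathbb C^2$ send $\lambda_\infty$ to the vector $c$ of this solution on $\Sigma_i$, and put
\begin{equation}\label{z}
z_i=|\det\Lambda_i| .
\end{equation}
This number does not depend on the isometry chosen in (\ref{low}). It plays the role of a redshift between $\Sigma_i$ and
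infinity. The DEC, (\ref{witten}) and (\ref{bterm}) give the matrix inequality
\[
E+\sigma(P)\ \ge\ \sum_i\Lambda_i^*Q_i\Lambda_i .
\]
On non-negative hermitian $2\times2$ matrices the function $\sqrt{\det}$ is monotone and superadditive, and
$\det(E+\sigma(P))=M^2$. Using (\ref{det}) we arrive at the additive inequality.

\begin{stmt}{Theorem 2}
Let an asymptotically Euclidean initial data set obey the DEC and have trapped boundary, enclosed by spheres
$\Sigma_1,\dots,\Sigma_n$ as above, with $\epsilon_i\le\epsilon_0$ and $\xi_i\le1$. Then
\begin{equation}\label{additive}
\sqrt{E^2-|P|^2}\ \ge\ \sum_{i=1}^nc_i\,r_i,\qquad c_i=\tfrac12\,z_i\sqrt{1-\xi_i}\,.
\end{equation}
\end{stmt}

No smallness is assumed here away from the spheres. To see the size of the $c_i$, call the holes \emph{$(L,\rho)$-separated} if
$N_0$ is the complement in $\mathbb R^3$ of open balls of radius $\rho$, whose centres $y_i$ are at least $4\rho$ apart, and on $N_0$
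\begin{equation}\label{sep}
|\partial^l(h-h_0)|\le L\,d^{-1-l}\quad(l\le4),\qquad |\partial^lK|\le L\,d^{-2-l}\quad(l\le3),
\end{equation}
where $d=\min_i|x-y_i|$. For $L/\rho$ small one may take $\epsilon_i=CL/\rho$. Then (\ref{local}) gives $\mathcal E_i\le CL$, so that
$\xi_i\le CL^3/(\rho r_i^2)$. We show in Section VIII that, for fixed $n$ and with all $\xi_i\le1$,
\begin{equation}\label{zone}
z_i=1+O(L/\rho).
\end{equation}
Hence $c_i\to\frac12$ as $\rho\to\infty$ with $L$ and $1/r_i$ bounded. A single sphere receding to infinity returns (\ref{penrose}).
For $n$ equal holes, the right side of (\ref{additive}) is asymptotically at least $\sqrt n$ times that of (\ref{penrose}).

In this regime the spinor and the condition on $\xi_i$ can be removed. By (\ref{sep}),
\[
2\mu=\partial_a(\partial_bh_{ab}-\partial_ah_{bb})+O(L^2d^{-4}),\qquad j_a=\partial_b\Pi_{ab}+O(L^2d^{-4}).
\]
Also $\mu\ge|j|_{h_0}-CL^2d^{-4}$ and $\int_{N_0}d^{-4}\le4\pi n/\rho$. The ADM flux integrals through $\Sigma_i$ equal
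$(e_i,p_i)+O(L^2/\rho)$. For the momentum this is (\ref{ep}). For the energy, the variation formula for $H$ shows that the flux and the
Hawking energy have the same linearisation at $h_0$, namely $-\frac1{8\pi}\big(\int\dot H+\rho^{-1}\dot a\big)$, where $a$ is the area
and a dot denotes the first variation. The divergence theorem now gives
\[
E-\sum e_i\ \ge\ \Big|P-\sum p_i\Big|-CnL^2/\rho .
\]
Apply Theorem 1 to each $\Omega_i$, and then the triangle inequality to the vectors $(p_i,r_i/2)$ and $(P-\sum p_i,0)$ in Euclidean
$\mathbb R^4$.

\begin{stmt}{Corollary 1}
There are absolute constants $\epsilon_1,C>0$ such that asymptotically Euclidean data with the DEC and trapped boundary, whose holes are
$(L,\rho)$-separated with $L\le\epsilon_1\rho$, satisfy
\[
E+C\,\frac{nL^2}{\rho}\ \ge\ \sqrt{|P|^2+\Big(\frac12\sum_{i=1}^nr_i\Big)^2}\,.
\]
\end{stmt}

Neither the coefficient $\frac12$ nor the order $L^2/\rho$ can be improved. Take the Brill-Lindquist data
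\[
h=\Big(1+\frac m{2|x-y_1|}+\frac m{2|x-y_2|}\Big)^4h_0,\qquad K=0,\qquad |y_1-y_2|=4\rho,
\]
with tiny spheres about $y_1,y_2$ as trapped boundary. Here $E=2m$, and $L$ is a fixed multiple of $m$. In $\Omega_i$ the term from the
other hole is at least $m/(10\rho)$, so $h$ dominates a Schwarzschild metric of mass $m+m^2/(10\rho)$. Therefore
$\frac12(r_1+r_2)\ge E+m^2/(5\rho)$.

\section{Passage to null hypersurfaces}

Since Theorem 1 needs no spacelike end, it also reaches null infinity. Consider a spacetime whose Einstein tensor satisfies the DEC, that
is, $G(X,Y)\ge0$ for future causal $X,Y$. Let $\cN=[0,\infty)\times S^2$ be a smooth null hypersurface with past directed, affinely
parametrised generator $k=\partial_s$. On the sections $\Sigma_s$, with metrics $\gamma_s$, take $\ell^-=k$, and let $\ell^+=\ell$ be the null
normal with $g(k,\ell)=2$. Put $S=\Sigma_0$.

We call $\cN$ \emph{asymptotically flat with Bondi energy $E_B$} if, in $C^3(S^2)$ as $s\to\infty$,
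\begin{equation}\label{bondi}
s^{-2}\gamma_s-\go=O(s^{-1}),\qquad s\theta^\pm-2=O(s^{-1}),\qquad \alpha=O(s^{-1}),
\end{equation}
and $e(\Sigma_s)\to E_B$. These are the usual asymptotics. If $\cN$ extends smoothly to a cut of a smooth past null infinity, each Bondi frame
fixes a scaling of $k$ for which they hold, and $E_B$ is the Bondi energy in that frame (see \cite{ms1}). The origin of $s$ may be put on any section.
By the Raychaudhuri equation $\partial_s\theta^-\le0$, so (\ref{bondi}) forces $\theta^->0$ everywhere. Thus the area element $dA_s$ increases with $s$.

Fix a large $T$. Near the part $0\le s\le T$ of $\cN$ choose coordinates $(v,s,x)$ with $\cN=\{v=0\}$ and $\partial_v=\ell$ on $\cN$. We construct
compact spacelike data in three steps.

The first step makes $S$ marginally trapped. It is Penrose's shell construction \cite{penrose}, except that we keep only one side of the shell,
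so that its density may have either sign. Put
\[
g_1=g+v\,w\,(\gamma_s)_{BC}\,dx^Bdx^C,\qquad w(s,x)=-\theta^+(0,x)\,\frac{dA_0}{dA_s}.
\]
Along $\cN$ this changes neither the metric nor $\nabla k$, hence not $\alpha$, and it replaces $\theta^+$ by $\theta^++w$. The null constraint
equations \cite{cp} express the one form $G(k,\cdot)$ along $\cN$ in terms of $\gamma_s$, $\alpha$ and $\theta^+$. The last enters only through the
term $(\partial_s+\theta^-)\theta^+$ of $G(k,\ell)$. Since $(\partial_s+\theta^-)w=0$, we have $G_1(k,\cdot)=G(k,\cdot)$. For $g_1$ the section $S$ has
$\theta^+=0$. As $w=O(s^{-2})$ in $C^3$, the section $\Sigma_T$ is still $O(1/T)$-round, and its Hawking energy is
\begin{equation}\label{eone}
e_1(\Sigma_T)=e(\Sigma_T)-\frac{\rho_T}{32\pi}\int\theta^-w\,dA_T\ \longrightarrow\ E_B+\frac1{16\pi}\int_S\theta^+dA_0\qquad(T\to\infty).
\end{equation}

The second step makes the energy condition strict in the direction $k$. Put $g_2=e^{2\eta\Phi}g_1$, where $\Phi=-s^2-bvs$. Along $\cN$,
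\[
-G_2(k,\cdot)=-G(k,\cdot)+2\eta Z+O(\eta^2),\qquad Z=\nabla^2\Phi(k,\cdot)-(\Box\Phi)\,g_1(k,\cdot),
\]
with derivatives taken in $g_1$. A future causal vector has the form $Y=-a_1k+a_2\ell+X$, with $X$ tangent to $\Sigma_s$, $a_1,a_2\ge0$ and
$|X|^2\le4a_1a_2$. The term $-s^2$ contributes at least $2a_1-C_T(a_2+|X|)$ to $Z(Y)$. On $\cN$ we have $\nabla(vs)=sk/2$, whence
$\nabla^2(vs)(k,\cdot)=\frac12g_1(k,\cdot)$ and $\Box(vs)=1+s\theta^-/2$. So the term $-bvs$ contributes $b(1+s\theta^-)a_2\ge ba_2$.
For $b$ large, $Z(Y)>0$ for all non-zero future causal $Y$. Since $-G(k,Y)\ge0$, compactness gives
\begin{equation}\label{strictnull}
G_2(-k,Y)>0
\end{equation}
for all such $Y$ and all small $\eta>0$. Both $\Phi$ and $d\Phi$ vanish on $S$, so $\theta^+$ remains zero there.

The third step tilts the hypersurface. Let $\Omega_\delta$ be the graph $v=\delta(e^{b's}-1)$ over $0\le s\le T$. For $b'$ large and then $\delta$ small,
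the metric induced by $g_2$ has
\[
h_{ss}\ge\delta,\qquad h_{sB}=O(\delta),\qquad h_{BC}=e^{-2\eta s^2}(\gamma_s)_{BC}+O(\delta).
\]
Thus $\Omega_\delta$ is spacelike, and $h\ge(1-O(\delta))\,e^{-2\eta T^2}\gamma_s$ as quadratic forms. The direction of its future normal tends uniformly
to that of $-k$ as $\delta\to0$. By (\ref{strictnull}) and continuity, its data obey the DEC. Its inner boundary is $S$, where $\nu+\tau$ is a positive
multiple of $\ell$, so $S$ is trapped. The pullback of $dA_0$ under $(s,x)\mapsto x$ is closed and has integral $|S|$ over every enclosing surface.
Since $dA_s\ge dA_0$, this gives
\[
A(\Omega_\delta)\ge(1-O(\delta))\,e^{-2\eta T^2}|S| .
\]

The outer boundary of $\Omega_\delta$ converges smoothly to $\Sigma_T$. Boost its null normals so that they converge as well, which the definition of
roundness allows however large the boost is. Apply Theorem 1, let $\delta\to0$, and then let $\eta\to0$. The result is
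$e_1(\Sigma_T)+O(1/T)\ge\sqrt{|S|/16\pi}$. Finally let $T\to\infty$ and use (\ref{eone}).

\begin{stmt}{Theorem 3}
Let $\cN$ be an asymptotically flat null hypersurface, with Bondi energy $E_B$ and initial section $S$, in a spacetime obeying the DEC. Then, whatever the
sign of $\theta^+$,
\begin{equation}\label{null}
E_B\ \ge\ \sqrt{\frac{|S|}{16\pi}}-\frac1{16\pi}\int_S\theta^+dA .
\end{equation}
\end{stmt}

Equality holds for every symmetric sphere of the Schwarzschild exterior in its rest frame, where $\theta^+=2r^{-1}(1-2m/r)$. The condition $\theta^+\le0$ is
independent of the Bondi frame, and the Bondi mass is the infimum of the energies over all frames. In the Schwarzschild spacetime of mass $m$, the scaling
$g(k,\partial_t)=1$ gives $E_B=m$. We obtain the following two cases.

\begin{stmt}{Corollary 2}
In a spacetime obeying the DEC, let the past outgoing null hypersurface of a spacelike sphere $S$ extend smoothly to a cut of a smooth past null infinity.

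(a) If $\theta^+\le0$ on $S$, the Bondi mass of the cut is at least $\sqrt{|S|/16\pi}$.

(b) In the Schwarzschild spacetime, with $g(k,\partial_t)=1$, one has $\int_S\theta^+dA+16\pi m\ge\sqrt{16\pi|S|}$.
\end{stmt}

Part (a) is the null Penrose inequality. It involves the area of $S$ itself. Part (b) is the inequality conjectured in \cite{bw}, where the integral is written
with the dual mean curvature vector. The two integrals agree because the first variation of area along the Killing field $\partial_t$ vanishes.

\section{Construction of the extension}

We now prove Lemma 1. The metric is a linearised version of the quasi-spherical construction of Bartnik \cite{bartnik} and Shi and Tam \cite{st}. For time
symmetric data, Wiygul \cite{wiygul} obtained an estimate of this kind from static extensions. Scale to $\rho=1$. A large absolute constant $B$ is chosen below,
and we require $B\epsilon\le1$. Until $B$ is chosen, the implied constants do not depend on it.

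Fix a cutoff $\chi(r)$ equal to $1$ near $r=1$ and to $0$ for $r\ge2$. Put
\[
\gamma_r=r^2\big(\go+\chi(r)(\gamma-\go)\big),\qquad h'=u^2dr^2+\gamma_r,\qquad u=1+f/r .
\]
For small $\epsilon$ we have $\partial_r\gamma_r>0$, which gives (b). Let $\bar R$ be the scalar curvature of $dr^2+\gamma_r$, and let $\bar H$ and $\mathcal K$
be the mean and Gauss curvatures of its leaves. For $1\le r\le2$,
\[
\bar R=2\mathcal K-2\partial_r\bar H-\tfrac32\bar H^2+O(\epsilon^2),\qquad
\bar H=\frac2r+\frac{\chi'}2\tr_{\go}(\gamma-\go)+O(\epsilon^2),
\]
and the second formula may be differentiated in $r$. The spherical mean of $\tr_{\go}(\gamma-\go)$ is $O(\epsilon^2)$, because $\gamma$ has area $4\pi$. By
Gauss-Bonnet the mean of $r^2\mathcal K-1$ is then $O(\epsilon^2)$ too. Thus $\bar R$ vanishes for $r\ge2$, is $O(\epsilon)$ in $C^1$, and has spherical means
$O(\epsilon^2)$.

Let $f$ solve
\begin{equation}\label{heat}
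2r\,\partial_rf-\Delta_{\go}f=\frac{B\epsilon^2}r-\frac{r^3}2\bar R,\qquad f|_{r=1}=\frac2{H-B\epsilon^2}-1 .
\end{equation}
This is the heat equation on $S^2$ in the time $\frac12\log r$. The initial value is $O(\epsilon)$ in $C^3$, and the source is $O(\epsilon/r)$ in $C^1$. The
maximum principle and the Schauder estimates give a smooth solution with
\[
|f|+|\mathring\nabla f|+|\mathring\nabla^2f|+r|\partial_rf|\le C\epsilon ,
\]
and with the corresponding bounds on all derivatives for $r\ge3$. The scalar curvature of $h'$ is
\begin{eqnarray}
R'&=&u^{-2}\bar R+2(1-u^{-2})\mathcal K-2u^{-1}\Delta_{\gamma_r}u+2u^{-3}\bar H\,\partial_ru\nonumber\\
&=&\bar R+\frac2{r^3}\big(2r\,\partial_rf-\Delta_{\go}f\big)+O(\epsilon^2r^{-4})
=\big(2B+O(1)\big)\epsilon^2r^{-4}.\label{scal}
\end{eqnarray}

Next we solve the flat momentum constraint. A tensor $a\,dr^2+r(dr\otimes\omega+\omega\otimes dr)+r^2\Theta$, with $\omega$ and $\Theta$ tangential, is
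divergence free for $h_0$ if and only if
\begin{equation}\label{flat}
r\partial_ra+2a-\tr\Theta+\dv\omega=0,\qquad r\partial_r\omega+3\omega+\dv\Theta=0,
\end{equation}
where traces and divergences are those of $\go$. Write $\alpha=\alpha_0+\alpha_1$, with $\alpha_0$ the $L^2$ projection onto the Killing one forms of $\go$. The
one form $\alpha_1+\frac12d\dv\alpha_1$ is orthogonal to the Killing forms. It is also orthogonal to each $dx_a$, since $\Delta_{\go}x_a=-2x_a$. It is therefore
orthogonal to all conformal Killing fields, and so equals $-\dv\hat\Theta$ for a smooth tracefree symmetric tensor $\hat\Theta$. The Schauder estimate for this
elliptic equation gives $\|\hat\Theta\|_{C^1}\le C\epsilon$. Then
\[
a=-r^{-2}\kappa,\qquad \omega=r^{-2}\alpha_1+r^{-3}\alpha_0,\qquad \Theta=r^{-2}\big(\hat\Theta+\tfrac12(\dv\alpha_1)\go\big)
\]
solve (\ref{flat}). Call the resulting tensor $\Pi'$, and put $K'=\Pi'-\frac12(\tr_{h'}\Pi')h'$.

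We have $|h'-h_0|+r|\partial h'|\le C\epsilon/r$ and $|\Pi'|+r|\partial\Pi'|\le C\epsilon/r^2$. With (\ref{scal}) this gives
\[
\mu'=\big(B+O(1)\big)\epsilon^2r^{-4},\qquad |j'|=O(\epsilon^2r^{-4}).
\]
At $r=1$ we have $H'=2/u=H-B\epsilon^2$, $\kappa'=u^{-2}\kappa$ and $\alpha'=u^{-1}\alpha$, so the right side of (\ref{jump}) is $O(\epsilon^2)$. Now fix $B$ so
large that the strict DEC and (\ref{jump}) both hold. The data are asymptotically Euclidean with $q=1$.

The flux of $\Pi'$ is independent of $r$, and its value at $r=1$ gives $P'=p$. For $r\ge2$ the metric is $h_0+(u^2-1)dr^2$, so $E'$ is the limit of the spherical
mean of $f$. At $r=1$ this mean is $e+O(\epsilon^2)$ by (\ref{elin}). Averaging (\ref{heat}) over $S^2$ shows that it converges and changes by $O(\epsilon^2)$ on
$[1,\infty)$. This proves (c) and completes the proof of Lemma 1.

\section{Boosting the boundary and regularisation of the corner}

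To prove Lemma 2, we place the data in a spacetime and bend the slice. On $(-t_0,t_0)\times\Omega$ consider
\[
g=-dt^2+h+2tK+t^2J,
\]
with $J$ a symmetric tensor on $\Omega$. At $t=0$ the Einstein tensor has $G_{tt}=\mu$ and $G_{ta}=j_a$, while $G_{ab}$ is $J_{ab}-(\tr J)h_{ab}$ plus terms
independent of $J$. So $J$ can be chosen to make $G_{ab}=j_aj_b/\mu$. Then $G=\mu^{-1}(\mu\,dt+j)\otimes(\mu\,dt+j)$ at $t=0$. As $\mu>|j|$, we get $G(X,Y)>0$ for all
non-zero future causal $X,Y$. By compactness this holds throughout if $t_0$ is small. Every spacelike hypersurface of this spacetime then has strict DEC.

Let $y$ be the distance to $\Sigma$ in $\Omega$. Take a smooth function $\zeta$ supported in $[0,1)$ with $\zeta(0)=0$, $\zeta'(0)=1$ and $|\zeta'|\le1$, and consider
the graph
\[
t=-\delta\,\zeta(y/\delta)\tanh\beta .
\]
It agrees with $\Omega$ for $y\ge\delta$. For $y\le\delta$ its metric is $(1-\zeta'^2\tanh^2\beta)\,dy^2+\gamma+O(\delta)$, so it is spacelike for small $\delta$. Its
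outer boundary is $\Sigma$, with outward normal $\cosh\beta\,\nu+\sinh\beta\,\tau$. This realises the boost (\ref{boost}). Map the graph to $\Omega$ by collapsing
$0\le y\le\delta$ to $y=0$, stretching $[\delta,\sqrt\delta]$ linearly onto $[0,\sqrt\delta]$, and using the identity elsewhere. The Lipschitz constant tends to $1$ as
$\delta\to0$, and (\ref{lip}) proves Lemma 2.

Lemma 3 follows the mollification idea of Miao \cite{miao}; for the corner condition with $K\ne0$ see \cite{tsang,jw}. Because our inequalities are strict, no conformal
correction is needed. Now let $y$ be the signed distance from the corner, increasing outwards, so that $h=dy^2+\gamma_y$. In local coordinates $(y,x)$,
\[
\mu=-\tfrac12\tr_\gamma\partial_y^2\gamma+F_0,\qquad j=\partial_y\big(\Pi(\partial_y,\cdot)\big)+F_1,
\]
where $F_0,F_1$ are smooth functions of $\gamma,\partial_x\gamma,\partial_x^2\gamma,\partial_y\gamma,\Pi,\partial_x\Pi$. Convolve $\gamma_y$ and $\Pi$ in $y$ with a standard
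even mollifier $\psi_\delta$, supported in $[-\delta,\delta]$ and non-increasing in $|y|$. At a point $y\ne0$, the mass of the kernel lying across the corner is at most
$\delta\psi_\delta(y)$. So every piecewise smooth quantity changes by $O(\delta(1+\psi_\delta))$, and the Lipschitz tensor $\gamma_y$ changes by $O(\delta)$. In addition,
$\partial_y^2\gamma$ and $\partial_y\Pi$ acquire $\psi_\delta$ times the jumps of $\partial_y\gamma$ and $\Pi$. The mollified data therefore have
\begin{eqnarray*}
\mu_\delta&=&\mu+(H-H')\,\psi_\delta+O(\delta(1+\psi_\delta)),\\
j_\delta&=&j+\big((\kappa-\kappa')\,dy+\alpha'-\alpha\big)\psi_\delta+O(\delta(1+\psi_\delta)).
\end{eqnarray*}
By the strict DEC and (\ref{jump}), $\mu_\delta-|j_\delta|\ge(c_0-O(\delta))(1+\psi_\delta)$ in a fixed collar, for some $c_0>0$. This extends to $y=0$ by continuity.
Away from $y=0$ the mollified data converge smoothly, so a fixed cutoff joins them to the original data without losing the strict DEC. The metrics converge uniformly,
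and Lemma 3 follows.

\section{Existence, uniqueness and size of the Sen-Witten spinor}

Assume the hypotheses of Theorem 2. The existence argument is the standard one \cite{bc}, once (\ref{bterm}) and (\ref{det}) have supplied the sign of the boundary terms.
For a smooth spinor $\phi$ of bounded support on $N_0$ which satisfies the APS condition, (\ref{witten}) gives
\begin{equation}\label{coercive}
\|\sD\phi\|_{L^2}\le\|\sW\phi\|_{L^2}.
\end{equation}
We also have $\|\phi/r\|_{L^2}\le C_N\|\sD\phi\|_{L^2}$, where $r$ is extended to a positive function and $C_N$ depends on the data. In the end this is Hardy's inequality,
since $K=o(1/r)$, and it spreads to the compact part by integration along curves. Let $\mathcal H$ be the completion of these spinors in the norm $\|\sD\phi\|_{L^2}$. By
(\ref{coercive}), the bounded operator $\sW:\mathcal H\to L^2$ is injective with closed range.

Let $\phi^*\in L^2$ be orthogonal to the range. The formal adjoint of $\sW$ is minus the Sen-Witten operator of $(h,-K)$. Since $\sA$ has no kernel and $\sigma(\nu)$
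interchanges its positive and negative subspaces, the adjoint boundary condition is again the APS condition. By boundary regularity \cite{bc}, $\phi^*$ is a smooth solution of
that problem. The hypotheses of Theorem 2 are invariant under $K\to-K$, so (\ref{coercive}) holds for $(h,-K)$. Apply it to $\phi^*$ cut off between the radii $r_0$ and $2r_0$.
The right side is $O(1/r_0)$, and Hardy's inequality gives $\phi^*=0$ as $r_0\to\infty$. Thus $\sW$ is an isomorphism.

Extend $\lambda_\infty$ smoothly so that it vanishes near $\partial N_0$. Then $\sW\lambda_\infty\in L^2$ because $q>1/2$, so $\sW\lambda=0$ has a unique solution in
$\lambda_\infty+\mathcal H$. The gradient and boundary terms in (\ref{witten}) are continuous on this affine space. The same identity with $\lambda_\infty=0$ shows that the
non-negative matter term is a bounded form on $\mathcal H$. Hence (\ref{witten}) and (\ref{bterm}) hold for the solution.

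It remains to prove (\ref{zone}). Scale to $\rho=1$, so that $L$ is small, and let the constants depend on $n$. Take a unit spinor $\lambda_\infty$ which is constant on all of
$N_0$ in the orthonormalised Cartesian frame. By (\ref{sep}), $|\sD\lambda_\infty|\le CLd^{-2}$, and $(\sA-1)\lambda_\infty=O(L)$ on $\Sigma_i$. The part of
$\lambda_\infty|_{\Sigma_i}$ orthogonal to $\mathcal V$ therefore has $H^1$ norm $O(L)$. Subtracting extensions of these parts supported in $d\le2$ gives a spinor $\lambda'$ with
the APS condition and $\|\sD\lambda'\|_{L^2}=O(L)$. By (\ref{coercive}), $\phi=\lambda-\lambda'$ has $\|\sD\phi\|_{L^2}=O(L)$. Now
\[
\|\,d|\phi|\,\|_{L^2}\le\|\sD\phi\|_{L^2}+\|K\|_{L^3}\|\phi\|_{L^6},\qquad \|K\|_{L^3}=O(L).
\]
The Sobolev inequality holds on $N_0$ with a uniform constant, since functions can be extended into each ball from the surrounding annulus. It absorbs the last term, and the trace
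inequality then gives $\|\phi\|_{L^2(\Sigma_i)}=O(L)$. Hence $|\Lambda_i\lambda_\infty|=1+O(L)$ for every unit $\lambda_\infty$. Both singular values of $\Lambda_i$ are $1+O(L)$,
which proves (\ref{zone}).

\section{Concluding remarks}

Given the Penrose inequality at spatial infinity, the mass required by a trapped boundary is already present, up to a quadratic error, inside any nearly round sphere around it.
The Sen-Witten spinor then adds these masses as four vectors. The horizon itself is handled by Theorem 0, so this is not the purely spinorial proof sought in \cite{lau}.

Theorem 2 requires the spheres $\Sigma_i$, and we have no lower bound for $z_i$ when the field between them is strong. We have not computed $\epsilon_0$ and $C$, or determined the
cases of equality in (\ref{null}). A version of Theorem 1 for spheres far from round, for instance with the Wang-Yau energy, would be the natural step towards an additive
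inequality for close binaries.

\end{document}
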